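\documentclass[12pt]{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\REV}{\mathrm{REV}}
\newcommand{\SPA}{\mathrm{SPA}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Multi-Item Auctions with One Sample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers several items to additive bidders whose values are independent and regular, but need not be identically distributed. She has one sample from each bidder's distribution and no other information. We show that second-price auctions with an entry fee computed from the sample earn at least one third of the optimal Bayesian revenue, for any numbers of bidders and items. The best previous guarantee for many bidders that we know of is one eighth, and it requires full knowledge of the distributions. The result follows from an upper bound on optimal revenue: twice the second-price revenue, plus, for each bidder, the expected minimum of two draws of her second-price surplus. Both coefficients in this bound are best possible. The method also shows that a sampled bundle price earns one quarter of the optimal revenue from a single buyer with any downward-closed demand constraint.
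\end{abstract}

\section{Introduction}\label{sec:intro}

Sellers with many items rarely know the distribution of every bidder's value for every item. Even when they do, the optimal mechanism may involve a continuum of lotteries, and truthful bidding in it may be optimal only for bidders who share the seller's beliefs. A simple alternative is to run a second-price auction for each item and to charge for participation. The fee then has to be set from whatever data the seller has.

We ask how much of the optimal revenue a seller can secure when her data consist of one past observation of each bidder. For one bidder with regular values, one half is attainable \citep{DRY2015,Huang2026}. For several bidders and several items, a constant fraction is attainable \citep{GK2016}, but the analysis starts from a bound that loses a factor of eight and then loses more to sampling. We show that \emph{one third} is attainable. The auction is dominant-strategy incentive compatible and ex post individually rational. The benchmark is the best Bayesian incentive compatible mechanism of a seller who knows the distributions.

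The auction works as follows. Each bidder faces the usual second-price item prices. With probability $2/3$, she must also pay an entry fee equal to the surplus that her own sample would have obtained at those prices. Let $\SPA$ be the revenue of the second-price auctions alone. Let $K$ be the sum over bidders of the expected minimum of the bidder's surplus and her sample's surplus. We prove that the optimal revenue satisfies
\[
\REV\;\le\;2\,\SPA+K,
\]
and that the auction earns at least one third of the right-hand side.

Each term has a source. Relative to the second-price auctions, a mechanism can gain by taking surplus from the winners or by selling to the losers. A bidder's surplus is private and variable, so taking much of it requires withholding items that she would have won. Regularity makes this costly enough that the net gain is at most $K$. Sales to losers add at most a second $\SPA$. We establish this last step by exchanging each bidder's value with an independent copy.

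The coefficients in the bound are optimal. We do not, however, determine the best guarantee obtainable from one sample. Our result places it between $1/3$ and the upper bound of $0.511$ known for one item and one bidder \citep{ABB2022}.

Section~\ref{sec:model} sets out the environment and the auction. Section~\ref{sec:bound} proves the upper bound and shows that it is sharp, and Section~\ref{sec:sample} derives the revenue guarantee. Section~\ref{sec:constrained} treats a buyer with constrained demand, and Section~\ref{sec:conclusion} concludes. The longer proofs are in the Appendix.

\paragraph{Related literature}

\citet{HN2017} began the comparison of simple and optimal mechanisms for an additive buyer, and \citet{BILW2020} showed that the better of separate sales and bundling earns a constant fraction of the optimum. For one buyer, the approximation factor is now known to lie between $2.19$ and $2.5$ \citep{GH2026}. For many bidders, \citet{Yao2015} obtained a constant factor by adding entry fees to second-price auctions, and \citet{CDW2016} lowered it to $8$. These results allow irregular distributions but require the seller to know them. A term for sales to losing bidders also appears in \citet{CDW2016}, who bound it by the revenue of optimal separate auctions. We bound it by the revenue of second-price auctions without reserves.

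The use of a sample as a price is due to \citet{DRY2015}, building on \citet{BK1996}. \citet{GK2016} brought it to additive bidders, and the idea of computing an entry fee from a sample is theirs. Our contribution is the analysis, which compares the auction directly with the optimum.

The closest paper is \citet{Huang2026}. For one bidder with regular values, he proves that optimal revenue is at most the expected minimum of two independent draws of the grand bundle's value. This is the case $n=1$ of our bound. We borrow three ideas from his proof: subtracting the bidder's utility from her total value, resampling one coordinate at a time, and using regularity through the inequality $F(1-F)\le xf$. His argument relies on the difference between value and utility being increasing. With competitors, the relevant difference is between second-price surplus and utility, and it can decrease, because a mechanism may serve a losing bidder. We therefore use an inequality that charges only for increases. One-sided inequalities of this kind are familiar from monotonicity testing \citep{GGLRS2000}. The exchange argument for losing bidders is in the spirit of \citet{vdBK1985}.

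\section{Model}\label{sec:model}

There are $n\ge1$ bidders and $m\ge1$ items, each in unit supply.
\begin{itemize}
\item \textbf{Bidder $i$} privately knows her values $v_i=(v_{i1},\dots,v_{im})$. Her value for a set of items is the sum of their values, and her utility is value minus payment.
\item \textbf{The seller} observes one sample $v_i'$ for each bidder. It is distributed as $v_i$ and is independent of the profile $v=(v_1,\dots,v_n)$.
\end{itemize}

\begin{assumption}[Independence and regularity]\label{ass:reg}
The values $v_{ij}$ are independent. Each has an atomless distribution $F_{ij}$ whose support is an interval in $[0,\infty)$. On the interior of the support, $F_{ij}$ has a continuous positive density $f_{ij}$, and the virtual value $x-(1-F_{ij}(x))/f_{ij}(x)$ is nondecreasing.
\end{assumption}

The distributions may differ across bidders and items, and their means may be infinite.

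\paragraph{The benchmark}

Consider one bidder, whose type $x$ ranges over the product of her supports. A \emph{truthful rule} is a measurable pair $(\pi,p)$, with $\pi(x)\in[0,1]^m$ and $p(x)\in\mathbb R$, whose utility $u(x)=x\cdot\pi(x)-p(x)$ satisfies
\begin{equation}\label{eq:IC}
u(x)\ge0
\qquad\text{and}\qquad
u(x)\ge x\cdot\pi(z)-p(z)\quad\text{for all types }x,z.
\end{equation}
By \eqref{eq:IC}, $u$ is convex and nondecreasing, and $\pi(x)$ is a subgradient of $u$ at $x$. Fixing $x$ in \eqref{eq:IC} also shows that $p(z)\ge-u(x)$ for all $z$, so payments are bounded below.

A mechanism gives item $j$ to bidder $i$ with probability $a_{ij}(v)$, where $\sum_i a_{ij}(v)\le1$. It is Bayesian incentive compatible and interim individually rational if each bidder's interim allocation $\pi_{ij}(v_i)=\E[a_{ij}(v)\mid v_i]$ and interim payment $p_i(v_i)$ form a truthful rule. We write $\REV$ for the supremum of $\sum_i\E[p_i(v_i)]$ over such mechanisms.

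\paragraph{Second-price auctions}

At item prices $\beta\in[0,\infty)^m$, a bidder of type $x$ obtains the surplus and makes the payment
\[
T_\beta(x)=\sum_j(x_j-\beta_j)^+,
\qquad
P_\beta(x)=\sum_j\beta_j\one_{\{x_j>\beta_j\}}.
\]
In separate second-price auctions, bidder $i$ faces the prices $\beta_{ij}=\max_{k\ne i}v_{kj}$, with $\beta_{ij}=0$ if $n=1$. Define
\begin{equation}\label{eq:defs}
\SPA=\sum_i\E\bigl[P_{\beta_i}(v_i)\bigr],
\qquad
K=\sum_i\E\bigl[\min\{T_{\beta_i}(v_i),\,T_{\beta_i}(v_i')\}\bigr].
\end{equation}
Thus $\SPA$ is the sum over items of the expected second-highest value.

\paragraph{The sample-fee auction}

The auction has three steps.
\begin{enumerate}
\item The seller collects bids and computes the prices $\beta_i$.
\item With probability $2/3$ she sets the entry fees $e_i=T_{\beta_i}(v_i')$. Otherwise she sets every $e_i=0$.
\item If $T_{\beta_i}(v_i)\ge e_i$, bidder $i$ receives each item with $v_{ij}>\beta_{ij}$ and pays $e_i+P_{\beta_i}(v_i)$. Otherwise she receives nothing and pays nothing.
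\end{enumerate}
No item goes to two bidders. Neither $\beta_i$ nor $e_i$ depends on bidder $i$'s bid, and the third step selects her best response to them. Hence, for every realization of the samples and the coin, truthful bidding is a dominant strategy and yields nonnegative utility.

\section{An Upper Bound on Optimal Revenue}\label{sec:bound}

We first compare an arbitrary truthful rule for one bidder with a reference rule. We then take the second-price auctions as the reference and sum over bidders.

\subsection{Comparing two rules}

Regularity enters only through the following lemma. The first part is the inequality used by \citet{Huang2026}.

\begin{lemma}\label{lem:reg}
If $F$ satisfies Assumption~\ref{ass:reg}, then $F(x)(1-F(x))\le xf(x)$ on the interior of its support, and $\sup_x x(1-F(x))<\infty$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:bound}.
\end{proof}

By the second part, the second-highest values and the minima in \eqref{eq:defs} have tails of order $t^{-2}$. So $\SPA$ and $K$ are finite.

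Let $X=(X_1,\dots,X_m)$ have independent coordinates, and let $X'$ be an independent copy. Write $X^{(j)}$ for $X$ with $X_j$ replaced by $X_j'$. The next lemma bounds the mean of a function $g$ that need not be monotone, using only the amount by which $g$ \emph{rises} when one coordinate rises.

\begin{lemma}[One-sided resampling]\label{lem:resample}
Let $T$ be nondecreasing in each coordinate, and let $g$ be bounded and measurable with $0\le g\le T$. Then
\[
\E[g(X)]\;\le\;\E\bigl[\min\{T(X),T(X')\}\bigr]
+\sum_j\E\Bigl[\bigl(g(X)-g(X^{(j)})\bigr)^+\one_{\{X_j>X_j'\}}\Bigr].
\]
\end{lemma}
\begin{proof}
See Appendix~\ref{app:bound}.
\end{proof}

We apply the lemma to the difference between the bidder's utilities under two rules. This difference rises in $x_j$ exactly where the reference rule allocates more of item $j$.

\begin{proposition}[Comparison with a reference rule]\label{prop:compare}
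Let the coordinates of $X$ satisfy Assumption~\ref{ass:reg}. Let $(\pi,p)$ and $(y,P)$ be truthful rules, and let $T$ be the utility of $(y,P)$. Then
\begin{equation}\label{eq:compare}
\E[p(X)]\;\le\;\E[P(X)]+\E\bigl[\min\{T(X),T(X')\}\bigr]
+\sum_j\E\bigl[X_j\,(\pi_j(X)-y_j(X))^+\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Let $u$ be the utility of $(\pi,p)$, and put
\[
w=T-u,\qquad
N(x)=\sum_jx_j(\pi_j(x)-y_j(x))^+,\qquad
\ell(x)=\sum_jx_j(y_j(x)-\pi_j(x))^+.
\]
Here $N$ is the value allocated beyond the reference rule, and $\ell$ is the value withheld. Since $p=x\cdot\pi-u$ and $P=x\cdot y-T$,
\begin{equation}\label{eq:identity}
p-P-N=w-\ell.
\end{equation}
Write $\kappa=\E[\min\{T(X),T(X')\}]$. We may assume that $P$ and $N$ are integrable and that $\kappa$ is finite, since otherwise \eqref{eq:compare} is trivial.

Fix $L>0$ and let $g=\min\{w^+,L\}$. Because $u\ge0$ and $T\ge0$, we have $0\le g\le T$. Fix all coordinates other than $j$. As functions of $x_j$, $u$ and $T$ are convex and Lipschitz, with derivatives $\pi_j$ and $y_j$ almost everywhere. So $g$ is Lipschitz in $x_j$, and almost everywhere
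\[
(\partial_jg)^+=(y_j-\pi_j)^+\,\one_{\{0<w<L\}}.
\]
On the event $X_j>X_j'$, the increment $(g(X)-g(X^{(j)}))^+$ is at most the integral of $(\partial_jg)^+$ over $(X_j',X_j)$. A point $s$ lies in that interval with probability $F_j(s)(1-F_j(s))$. By Lemma~\ref{lem:reg}, conditional on the other coordinates,
\[
\E\Bigl[\bigl(g(X)-g(X^{(j)})\bigr)^+\one_{\{X_j>X_j'\}}\Bigr]
\le\int F_j(1-F_j)\,(\partial_jg)^+\,\dd s
\le\int s\,(\partial_jg)^+f_j(s)\,\dd s.
\]
Averaging over the other coordinates and summing over $j$, Lemma~\ref{lem:resample} gives
\begin{equation}\label{eq:truncated}
\E[g]\le\kappa+\E\bigl[\ell\,\one_{\{0<w<L\}}\bigr].
\end{equation}

On $\{w<L\}$, \eqref{eq:identity} gives $\ell\le L+P+N-p$. As $p$ is bounded below, the last expectation in \eqref{eq:truncated} is finite and can be subtracted. Moreover, $g\ge w\one_{\{0<w<L\}}$, and $w-\ell\le0$ on $\{w\le0\}$. Hence
\[
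\E\bigl[(p-P-N)\one_{\{w<L\}}\bigr]
=\E\bigl[(w-\ell)\one_{\{w<L\}}\bigr]\le\kappa.
\]
The function $p-P-N$ is bounded below by an integrable function. Letting $L\to\infty$, Fatou's lemma yields $\E[p-P-N]\le\kappa$.
\end{proof}

\subsection{Sales to Losing Bidders}

An interim rule depends only on the bidder's own type. We therefore compare it with item prices generated by an \emph{independent copy} of her competitors. The last term of \eqref{eq:compare} then counts the value of items that she receives in the mechanism but would have lost against the copy.

Even the highest bidder may lose against the copy, so this value is not bounded by the second-highest value profile by profile. The bound does hold in expectation.

\begin{lemma}[Losing against a copy]\label{lem:swap}
Let $Z_1,\dots,Z_n$ be independent, nonnegative and atomless, and let $\tilde Z$ be an independent copy of $Z$. For every $t\ge0$,
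\begin{equation}\label{eq:swap}
\Pr\bigl[\,t<Z_i<\tilde Z_k\text{ for some }i\ne k\,\bigr]
\;\le\;
\Pr\bigl[\,Z_i>t\text{ for at least two }i\,\bigr].
\end{equation}
Consequently, $\E\bigl[\max_iZ_i\one_{\{Z_i\le\max_{k\ne i}\tilde Z_k\}}\bigr]$ is at most the expected second-highest of the $Z_i$.
\end{lemma}
\begin{proof}
See Appendix~\ref{app:bound}.
\end{proof}

\begin{proposition}[Revenue bound]\label{prop:bound}
Under Assumption~\ref{ass:reg}, for all $n$ and $m$,
\begin{equation}\label{eq:bound}
\REV\;\le\;2\,\SPA+K.
\end{equation}
\end{proposition}

\begin{proof}
Fix a mechanism with allocation $a$ and interim rules $(\pi_i,p_i)$. Let $\tilde v$ be a copy of $v$, independent of $v$ and of the samples, and put $\tilde\beta_{ij}=\max_{k\ne i}\tilde v_{kj}$.

Condition on $\tilde v$ and apply Proposition~\ref{prop:compare} to bidder $i$. The reference rule posts the item prices $\tilde\beta_i$. Its allocation is $y_j(x)=\one_{\{x_j>\tilde\beta_{ij}\}}$, its payment is $P_{\tilde\beta_i}$, and its utility is $T_{\tilde\beta_i}$. For this rule,
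\[
(\pi_{ij}-y_j)^+=\pi_{ij}\one_{\{x_j\le\tilde\beta_{ij}\}}.
\]
Now average over $\tilde v$ and sum over $i$. Since $(v_i,v_i',\tilde\beta_i)$ has the same law as $(v_i,v_i',\beta_i)$,
\[
\sum_i\E[p_i(v_i)]
\le\SPA+K+\sum_j\sum_i\E\bigl[v_{ij}\,\pi_{ij}(v_i)\one_{\{v_{ij}\le\tilde\beta_{ij}\}}\bigr].
\]
Because $\tilde v$ is independent of $v$, we can replace $\pi_{ij}(v_i)$ by $a_{ij}(v)$ in the last expectation. As $\sum_ia_{ij}(v)\le1$, the term for item $j$ is at most
\[
\E\Bigl[\max_i\,v_{ij}\one_{\{v_{ij}\le\tilde\beta_{ij}\}}\Bigr].
\]
By Lemma~\ref{lem:swap}, this is at most the expected second-highest value for item $j$. The sum over $j$ is therefore at most $\SPA$.
\end{proof}

\subsubsection{Examples}

Two single-item markets show that \eqref{eq:bound} cannot be improved. The calculations are in Appendix~\ref{app:examples}.

\begin{example}[The coefficient on $K$]\label{ex:K}
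One bidder has a value with $1-F(x)=1/(1+x)$. Then $\SPA=0$ and $\REV=K=1$. So the coefficient on $K$ cannot be lowered, however large the coefficient on $\SPA$.
\end{example}

\begin{example}[The coefficient on $\SPA$]\label{ex:SPA}
Bidder 1's value is uniform on $[1,1+\varepsilon]$, and bidder 2's value has $1-F(x)=r/(r+x)$. As $\varepsilon\to0$ and then $r\to\infty$, the ratio $(\REV-K)/\SPA$ tends to $2$. So with coefficient $1$ on $K$, the coefficient on $\SPA$ cannot be lowered.
\end{example}

\section{Value of One Sample for Revenue}\label{sec:sample}

A fee drawn from the distribution of the bidder's own surplus is accepted at least half of the time. A bidder who declines it also withholds her item payments. However, those who decline tend to be those who would have paid less, so at least half of the item payments survive.

We use the inequality of \citet{Harris1960}: if $X$ has independent coordinates, and $\phi$ and $\psi$ are bounded and nondecreasing, then $\E[\phi(X)\psi(X)]\ge\E[\phi(X)]\E[\psi(X)]$.

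\begin{lemma}[Revenue with the fee]\label{lem:fee}
When the fees $e_i=T_{\beta_i}(v_i')$ are charged, expected revenue is at least $(\SPA+K)/2$.
\end{lemma}

\begin{proof}
Fix $i$ and condition on the other bidders' values. Write $T=T_{\beta_i}(v_i)$, $T'=T_{\beta_i}(v_i')$ and $P=P_{\beta_i}(v_i)$. Bidder $i$ pays $(T'+P)\one_{\{T\ge T'\}}$.

We have $\min\{T,T'\}\le T'\one_{\{T\ge T'\}}+T\one_{\{T'\ge T\}}$, and the two terms on the right have the same mean. So the expected fee paid is at least $\E[\min\{T,T'\}]/2$.

Both $P$ and $\Pr[T\ge T'\mid v_i]$ are bounded nondecreasing functions of $v_i$. By Harris's inequality,
\[
\E\bigl[P\one_{\{T\ge T'\}}\bigr]\ge\E[P]\,\Pr[T\ge T']\ge\tfrac12\E[P].
\]
Add the two bounds, average over the other bidders, and sum over $i$.
\end{proof}

\begin{proposition}[One sample earns one third]\label{prop:main}
Under Assumption~\ref{ass:reg}, for all $n$ and $m$, the sample-fee auction earns at least $\REV/3$.
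\end{proposition}

\begin{proof}
By Lemma~\ref{lem:fee} and Proposition~\ref{prop:bound}, its expected revenue is at least
\[
\frac13\,\SPA+\frac23\cdot\frac{\SPA+K}{2}
=\frac{2\,\SPA+K}{3}\ge\frac{\REV}{3}.\qedhere
\]
\end{proof}

\begin{remark}[Dropping the coin]
If the fee is always charged, the same two results give a guarantee of $1/4$. When $n=1$ they give $1/2$, since then $\SPA=0$.
\end{remark}

The guarantee carries over to a seller with full information and, when bidders are symmetric, to a seller with none.

\begin{corollary}[Known distributions]\label{cor:known}
Under Assumption~\ref{ass:reg}, some deterministic, dominant-strategy incentive compatible and ex post individually rational mechanism earns at least $\REV/3$. It consists of second-price auctions without reserves, together with entry fees.
\end{corollary}
\begin{proof}
Fix a realization of the samples and the coin at which expected revenue is at least its mean.
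\end{proof}

\begin{corollary}[No samples]\label{cor:iid}
Suppose that $n\ge2$ and that the vectors $v_i$ are identically distributed. Then a dominant-strategy auction that uses no information about the distributions earns at least $\frac{n-1}{3n}\REV$.
\end{corollary}
\begin{proof}
Exclude bidder $n$ and use her bid as the sample for all the others. Proposition~\ref{prop:main} did not require the samples to be independent of one another, so this earns one third of the optimal revenue from $n-1$ bidders. That revenue is at least $\frac{n-1}{n}\REV$: take any $n$-bidder mechanism and simulate the bidder whose expected payment is smallest.
\end{proof}

\section{Bundling with Constrained Demand}\label{sec:constrained}

So far the reference rule has posted item prices. Other choices in Proposition~\ref{prop:compare} cover buyers who are not additive.

Consider one buyer whose item values $X$ satisfy Assumption~\ref{ass:reg}, and who can use only sets in a nonempty downward-closed family $\mathcal F$. She values a set of items at the largest total value of a subset in $\mathcal F$. Unit demand and matroid constraints are special cases. Let
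\[
V(x)=\max_{S\in\mathcal F}\sum_{j\in S}x_j
\]
be her value for the grand bundle. Let $\REV_{\mathcal F}$ be the supremum of revenue over all menus of lotteries.

\begin{proposition}[Constrained demand]\label{prop:constrained}
For every such $\mathcal F$,
\[
\REV_{\mathcal F}\le2\,\E\bigl[\min\{V(X),V(X')\}\bigr].
\]
Offering the grand bundle at the price $V(X')$, computed from one sample, earns at least $\REV_{\mathcal F}/4$.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:constrained}.
\end{proof}

The reference rule here gives everything away. The items left out of the buyer's favorite set play the role of the losing bidders. A mechanism can gain from allocating them only to the extent that the buyer has two disjoint sets of high value.

\section{Discussion and Conclusion}\label{sec:conclusion}

\paragraph{The remaining gap}

Second-price auctions with entry fees cannot guarantee more than one half of the optimal revenue, even when the distributions are known. The example is due to \citet{Huang2026}. One bidder has a value uniform on $[1-\varepsilon,1]$ for one item, and a value distributed as in Example~\ref{ex:K} for another. Separate prices earn arbitrarily close to $2-\varepsilon$. An entry fee is then just a bundle price, and no bundle price earns more than $1$.

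The best guarantee of this auction format thus lies between $1/3$ and $1/2$, and we have not located it. Proposition~\ref{prop:bound} is sharp, but Lemma~\ref{lem:fee} is not sharp in the same markets. In Example~\ref{ex:SPA} with large $r$, for instance, the two bounds are both close to tight only because $\SPA$ is small relative to $K$, and a fee that is always charged then earns nearly one half. An improvement would have to use this interaction between the two bounds.

\paragraph{Conclusion}

With independent regular values, optimal revenue is controlled by two features of the second-price auctions: their revenue, and the smaller of two draws of each bidder's surplus. One sample per bidder is enough to collect a fixed share of each. A seller who has only this information, and who insists on dominant strategies, keeps at least one third of what full knowledge and arbitrary Bayesian mechanisms would provide. The exact one-sample constant remains open, as does the extension of Proposition~\ref{prop:constrained} to competing bidders with a comparably small loss.

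\begin{thebibliography}{99}

\bibitem[Allouah et~al.(2022)]{ABB2022}
Allouah, A., A. Bahamou, and O. Besbes (2022). Pricing with samples. \emph{Operations Research} 70(2).

\bibitem[Babaioff et~al.(2020)]{BILW2020}
Babaioff, M., N. Immorlica, B. Lucier, and S.~M. Weinberg (2020). A simple and approximately optimal mechanism for an additive buyer. \emph{Journal of the ACM} 67(4).

\bibitem[Bulow and Klemperer(1996)]{BK1996}
Bulow, J. and P. Klemperer (1996). Auctions versus negotiations. \emph{American Economic Review} 86(1).

\bibitem[Cai et~al.(2016)]{CDW2016}
Cai, Y., N.~R. Devanur, and S.~M. Weinberg (2016). A duality based unified approach to Bayesian mechanism design. \emph{Proceedings of STOC}.

\bibitem[Dhangwatnotai et~al.(2015)]{DRY2015}
Dhangwatnotai, P., T. Roughgarden, and Q. Yan (2015). Revenue maximization with a single sample. \emph{Games and Economic Behavior} 91.

\bibitem[Giannakopoulos and Hahn(2026)]{GH2026}
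Giannakopoulos, Y. and J. Hahn (2026). On the power of determinism in multi-item auctions. arXiv:2609.35711.

\bibitem[Goldner and Karlin(2016)]{GK2016}
Goldner, K. and A.~R. Karlin (2016). A prior-independent revenue-maximizing auction for multiple additive bidders. \emph{Proceedings of WINE}.

\bibitem[Goldreich et~al.(2000)]{GGLRS2000}
Goldreich, O., S. Goldwasser, E. Lehman, D. Ron, and A. Samorodnitsky (2000). Testing monotonicity. \emph{Combinatorica} 20(3).

\bibitem[Harris(1960)]{Harris1960}
Harris, T.~E. (1960). A lower bound for the critical probability in a certain percolation process. \emph{Proceedings of the Cambridge Philosophical Society} 56.

\bibitem[Hart and Nisan(2017)]{HN2017}
Hart, S. and N. Nisan (2017). Approximate revenue maximization with multiple items. \emph{Journal of Economic Theory} 172.

\bibitem[Huang(2026)]{Huang2026}
Huang, Y. (2026). A Bulow--Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973.

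\bibitem[van den Berg and Kesten(1985)]{vdBK1985}
van den Berg, J. and H. Kesten (1985). Inequalities with applications to percolation and reliability. \emph{Journal of Applied Probability} 22(3).

\bibitem[Yao(2015)]{Yao2015}
Yao, A.~C.-C. (2015). An $n$-to-1 bidder reduction for multi-item auctions and its applications. \emph{Proceedings of SODA}.

\end{thebibliography}

\newpage
\appendix

\section{Proofs for Section~\ref{sec:bound}}\label{app:bound}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
For $q\in(0,1)$, let $x=F^{-1}(1-q)$ and $R(q)=qx$. Then $R'(q)=x-q/f(x)$ is the virtual value at $x$, which is nonincreasing in $q$. So $R$ is concave and nonnegative, and it lies below each of its tangents. In particular, it is bounded, which gives the second claim. The tangent at $q$ is nonnegative at $1$, so
\[
0\le R(q)+(1-q)R'(q)=x-\frac{q(1-q)}{f(x)}.
\]
This is the first claim.
\end{proof}

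\begin{proof}[Proof of Lemma~\ref{lem:resample}]
Fix $t\ge0$, and let $A=\one_{\{g>t\}}$ and $B=\one_{\{T>t\}}$. Since $A\le B$,
\begin{equation}\label{eq:level}
\E[A]=\E[A]\E[B]+\Cov(A,B)\le\E[B]^2+\Cov(A,B).
\end{equation}
Let $B_j(x)=\E[B(x_1,\dots,x_j,X_{j+1},\dots,X_m)]$. This function takes values in $[0,1]$, and it is nondecreasing in $x_j$ because $T$ is. Telescoping gives
\[
\Cov(A,B)=\sum_j\E\bigl[A(X)\bigl(B_j(X)-B_{j-1}(X)\bigr)\bigr]
=\sum_j\E\bigl[A(X)\bigl(B_j(X)-B_j(X^{(j)})\bigr)\bigr],
\]
since $\E[B_j(X^{(j)})\mid X]=B_{j-1}(X)$. Exchanging $X_j$ and $X_j'$ preserves their joint law. The $j$th term therefore equals
\[
\E\Bigl[\bigl(A(X)-A(X^{(j)})\bigr)\bigl(B_j(X)-B_j(X^{(j)})\bigr)\one_{\{X_j>X_j'\}}\Bigr].
\]
On $\{X_j>X_j'\}$ the second factor lies in $[0,1]$. So \eqref{eq:level} implies
\[
\Pr[g(X)>t]\le\Pr[T(X)>t]^2
+\sum_j\Pr\bigl[g(X)>t\ge g(X^{(j)}),\ X_j>X_j'\bigr].
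\]
Integrating over $t\in[0,\infty)$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
Condition on the unordered pairs $\{Z_i,\tilde Z_i\}=\{l_i,h_i\}$, where $l_i<h_i$. Almost surely, all $2n$ numbers are distinct. The remaining randomness is an independent fair choice, for each $i$, of whether $Z_i=h_i$ or $Z_i=l_i$. Say that $i$ is \emph{up} if $Z_i=h_i$.

Call $i$ \emph{double} if $l_i>t$, and \emph{single} if $l_i\le t<h_i$. The other indices affect neither event in \eqref{eq:swap}, so we ignore them. Call a pattern of choices \emph{good} if there is no pair $i\ne k$ with $t<Z_i<\tilde Z_k$. Call it \emph{sparse} if at most one $Z_i$ exceeds $t$. All patterns are equally likely, so it suffices to show that there are at least as many good patterns as sparse ones.

\emph{Case 1: at least two doubles.} No pattern is sparse.

\emph{Case 2: no double, and $s$ singles.} A pattern is sparse when at most one single is up, so there are $s+1$ sparse patterns. For $r=0,\dots,s$, consider the pattern in which exactly the $r$ singles with the largest $h_i$ are up. In it, every $Z_i>t$ exceeds every $\tilde Z_k$. This gives $s+1$ good patterns.

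\emph{Case 3: exactly one double, $d$.} Since $Z_d>t$ always, a pattern is sparse when no single is up. There are two such patterns. We exhibit two good ones.

In the first, $d$ is up, and a single $i$ is up if and only if $h_i>h_d$. Every $Z_i>t$ is then at least $h_d$, and every $\tilde Z_k$ is below $h_d$. So the pattern is good.

For the second, suppose that some single has $h_i\in(l_d,h_d)$. Let $d$ be up, and let a single $i$ be up if and only if $h_i>l_d$. Every $Z_i>t$ then exceeds $l_d$, and every $\tilde Z_k$ is at most $l_d$. This pattern is good and differs from the first.

If no single has $h_i\in(l_d,h_d)$, take the first pattern and reverse the choice for $d$. The singles that are up have $Z_i>h_d$, and the other singles have $\tilde Z_i<l_d$. The only solution of $t<Z_i<\tilde Z_k$ is then $i=k=d$, so this pattern is also good.

This proves \eqref{eq:swap}. Up to a null set, the event on its left is the event that $\max_iZ_i\one_{\{Z_i\le\max_{k\ne i}\tilde Z_k\}}$ exceeds $t$. Integrating over $t$ gives the second claim.
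\end{proof}

\section{Details for the Examples}\label{app:examples}

\subsection{Example~\ref{ex:K}}

The virtual value is constant at $-1$, so the distribution is regular. A price $H$ earns $H/(1+H)$, which tends to $1$. Also $K=\int_0^\infty(1+x)^{-2}\,\dd x=1$. Proposition~\ref{prop:bound} then gives $\REV=1$.

\subsection{Example~\ref{ex:SPA}}

Both distributions are regular. Offer the item to bidder 2 at price $H$, and sell it to bidder 1 at price $1$ if bidder 2 declines. This earns $(r+1)H/(r+H)$, so $\REV\ge r+1$.

Replacing bidder 1's value by the constant $1$ changes $\SPA$ by at most $\varepsilon$ and $K$ by at most $2\varepsilon$. Hence, as $\varepsilon\to0$,
\[
\SPA\to\sigma:=\int_0^1\frac{r}{r+x}\,\dd x=r\ln\Bigl(1+\frac1r\Bigr),
\]
and
\[
K\to(1-\sigma)+\int_1^\infty\frac{r^2}{(r+x)^2}\,\dd x=1-\sigma+\frac{r^2}{r+1}.
\]
It follows that
\[
\liminf_{\varepsilon\to0}\frac{\REV-K}{\SPA}\ge1+\frac{r}{(r+1)\sigma}.
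\]
The right-hand side tends to $2$ as $r\to\infty$. By Proposition~\ref{prop:bound}, the ratio never exceeds $2$.

\section{Proof of Proposition~\ref{prop:constrained}}\label{app:constrained}

Fix a menu of lotteries that includes the option of buying nothing. Type $x$ chooses a lottery, pays $p(x)$, and uses a best feasible subset of the items she receives. Let $\pi_j(x)$ be the probability that she uses item $j$. Her utility is $x\cdot\pi(x)-p(x)$. Any other type can choose the same lottery and use the same subsets. So $(\pi,p)$ is a truthful rule.

Let $S^*(x)\in\mathcal F$ attain $V(x)$, with ties broken in a fixed order. Let $y(x)$ be its indicator vector, and let $P=0$. This is a truthful rule with utility $V$. Write $\kappa=\E[\min\{V(X),V(X')\}]$. Proposition~\ref{prop:compare} gives
\[
\E[p(X)]\le\kappa+\E[N(X)],
\qquad
N(x)=\sum_{j\notin S^*(x)}x_j\pi_j(x).
\]
Because $\mathcal F$ is downward closed, $N(x)$ is an average of the values of feasible sets disjoint from $S^*(x)$. So $N(X)>t$ implies the event $E_0$ that two disjoint feasible sets each have value above $t$.

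We claim that $\Pr[E_0]\le\Pr[V(X)>t]^2$. This is an instance of the inequality of \citet{vdBK1985}, and we recall the argument. For $k=0,\dots,m$, let $E_k$ be the event that there are $S_1,S_2\in\mathcal F$, with no common element greater than $k$, such that
\[
\sum_{j\in S_1}X_j>t
\qquad\text{and}\qquad
\sum_{j\in S_2,\ j\le k}X_j'+\sum_{j\in S_2,\ j>k}X_j>t.
\]
Fix all variables except $X_k$ and $X_k'$. For suitable $c_1,c_2\in[-\infty,\infty]$, the event $E_{k-1}$ has a witness with $k\notin S_2$ exactly when $X_k>c_1$, and a witness with $k\notin S_1$ exactly when $X_k>c_2$. Thus $E_{k-1}=\{X_k>\min\{c_1,c_2\}\}$. The event $E_k$ contains both $\{X_k>c_1\}$ and $\{X_k'>c_2\}$. Hence $\Pr[E_k]\ge\Pr[E_{k-1}]$. Since $\Pr[E_m]=\Pr[V(X)>t]^2$, the claim follows.

Integrating over $t$ gives $\E[N(X)]\le\kappa$, so $\REV_{\mathcal F}\le2\kappa$. The bundle price $V(X')$ earns $\E[V(X')\one_{\{V(X)\ge V(X')\}}]\ge\kappa/2$, as in the proof of Lemma~\ref{lem:fee}. This is at least $\REV_{\mathcal F}/4$. \qed

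\end{document}
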